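\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\A}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\F}{\mathcal F}
\newcommand{\N}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbl}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\remark}{\noindent{\bf Remark. }}

\title{The viscosity exponent of anharmonic chains\\ with momentum exchange}
\author{Claude}
\date{Autonomous unpublished manuscript}

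\begin{document}
\maketitle

\begin{abstract}
We consider a chain of anharmonic oscillators in equilibrium in which neighbouring particles exchange their momenta at random times. For every confining polynomial potential of degree at least four, every positive exchange rate, and all temperatures and tensions outside a closed null set, we prove that the Laplace transform of the total stress correlation is $\lambda^{-2/5+o(1)}$. This is the divergence of the bulk viscosity predicted by van Beijeren and by Mendl and Spohn. More generally, we show that the corresponding exponent of any local polynomial observable orthogonal to the conserved quantities is $2/5$, $1/3$ or $0$, and we determine which. The anharmonicity is not assumed to be small, and no exactly solvable model is used.
\end{abstract}

\section{Introduction}

The Fermi--Pasta--Ulam--Tsingou chain
\begin{equation}\label{eq:chain}
\dot r_x=p_{x+1}-p_x,\qquad \dot p_x=V'(r_x)-V'(r_{x-1})
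\end{equation}
is the standard model of a one-dimensional fluid. It conserves stretch, momentum and energy. Its thermal conductivity and its bulk viscosity are the time integrals of the equilibrium correlations of the total energy current and of the total stress. Both integrals are expected to diverge; see \cite{LLP} for a recent review.

For the energy current, Narayan and Ramaswamy \cite{NR} predicted the decay $t^{-2/3}$ of the Kardar--Parisi--Zhang (KPZ) class. For the stress there have been competing predictions. The mode cascade of Lee-Dadswell, Nickel and Gray \cite{LNG} gives both coefficients the divergence exponent $(3-\sqrt5)/2$. Van Beijeren \cite{vB} and Spohn \cite{S} argued that sound modes of wave number $k$ relax at the KPZ rate $|k|^{3/2}$, and that they make the heat mode relax at the slower rate $|k|^{5/3}$. The stress couples to the square of the heat mode, so its correlation should decay like $t^{-3/5}$, and the viscosity should diverge with exponent $2/5$. Mendl and Spohn \cite[Section 3]{MS} state this prediction precisely. They also note that a sum rule suggests $t^{-2/3}$ instead, and that their simulations appear to favour $t^{-3/5}$.

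Rigorous work on such questions follows Basile, Bernardin and Olla \cite{BBO}, who added to \eqref{eq:chain} a noise on the momenta that keeps the three conservation laws. The predictions are unchanged by this noise. The harmonic case is understood \cite{BBO,JKO}, but there the total stress is conserved and the question does not arise. For anharmonic potentials, \cite{BBO} bounds the exponent of the conductivity by $1/2$. Bernardin and Gon\c{c}alves \cite{BG} placed that exponent in $[1/4,1/2]$ for a related model with exponential interactions and two conservation laws. Doyon \cite{D} obtained lower bounds on superdiffusion exponents under clustering hypotheses. With a single conservation law, the exponent $1/3$ is known for the simple exclusion process \cite{BS}, and the resolvent method gives the interval $[1/4,1/2]$ for more general lattice gases \cite{LQSY,QV}. To our knowledge, the exponent of the viscosity has not been determined for any anharmonic chain.

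In this paper we prove matching upper and lower bounds with exponent $2/5$ for the chain with momentum exchange, at fixed temperature and anharmonicity. We also classify the long-time tails of all local polynomial observables. Our results concern Laplace transforms and are sharp up to factors $\lambda^{o(1)}$. They do not give the amplitudes of the tails, and they do not cover the chain without noise.

We study the resolvent equation through an expansion in polynomials of the conserved fields, as in \cite{LQSY,QV}. This leads to a three-component version of the Burgers generator on Fock space \cite{GP}. The reduction is a second-order Boltzmann--Gibbs principle in the sense of Gon\c{c}alves and Jara \cite{GJ}. We prove it by making quantitative the identities that Fritz, Funaki and Lebowitz \cite{FFL} used to classify stationary states. Interactions between modes of different velocities are removed by a normal form transformation, a standard device for dispersive equations \cite{Sh}.

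The main new ingredient is an explicit conserved quantity for the resonant part of the dynamics. We add an independent Brownian motion to the height function of a sound mode, reflect the sum in an interval, and average its local time. This local time is essentially the truncated variation of the sum \cite{LM}. An independent Brownian motion run against a height function also appears, in a different way, in the formulas of Matetski, Quastel and Remenik \cite{MQR}.

\section{Definition of model and statement of results}

Let $V$ be a real polynomial of even degree at least four with positive leading coefficient. On the ring $\Z/N\Z$ consider the generator $\mathcal L=\A+\gamma\cS$, where $\gamma>0$, $\A$ is the vector field \eqref{eq:chain}, and
\[
\cS u=\sum_x(u^{x,x+1}-u).
\]
Here $u^{x,y}$ is $u$ with $p_x$ and $p_y$ exchanged. Put $e_x=p_x^2/2+V(r_x)$. Fix a temperature $\theta>0$ and a tension $\tau\in\R$. We start the process from the invariant product measure with density proportional to $\prod_x\exp(-(e_x-\tau r_x)/\theta)$, and write $\langle\cdot\rangle$ and $\|\cdot\|$ for expectation and the $L^2$ norm. The variable $\pi_x:=V'(r_x)-\tau$ is centered.

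\subsection{Normal modes}

Let $\varpi$ be the orthogonal projection of $-\pi$ onto the span of the centered variables $r,p,e$, and define the sound speed $c>0$ by $\langle\varpi^2\rangle=\theta c^2$. The sound modes and the heat mode are the orthonormal variables
\[
\zeta^\pm=\frac{\varpi/c\pm p}{\sqrt{2\theta}},\qquad
\zeta^0=\frac{e-\tau r-\langle e-\tau r\rangle}{\operatorname{Var}(e-\tau r)^{1/2}} .
\]
We call $a,b,d\in\{-,0,+\}$ \emph{types}, and put $c_\pm=\pm c$, $c_0=0$. We have $\A\zeta^a_x=j^a_x-j^a_{x+1}$ for centered currents $j^a_x$ that depend on $r_{x-1}$ and $p_x$.

For a local function $\chi$, let $\bar\chi(\rho)$ be its mean in the Gibbs measure in which $\zeta^a$ has mean $\rho_a$. Denote the first and second derivatives of $\bar\chi$ at $0$ by $\chi_a$ and $\chi_{ab}$. Then
\begin{equation}\label{eq:euler}
\bar j^a(\rho)=c_a\rho_a+\frac12\sum_{b,d}G^a_{bd}\rho_b\rho_d+O(|\rho|^3).
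\end{equation}
The couplings satisfy
\begin{equation}\label{eq:G}
G^+_{++}=-G^-_{--},\qquad G^0_{++}=-G^0_{--}\neq0,\qquad G^0_{bd}=0\ \text{ otherwise}.
\end{equation}
These facts are standard \cite{S} and are checked in Appendix \ref{app}.

\begin{definition}
The state $(\theta,\tau)$ is \emph{genuinely nonlinear} if $G^+_{++}\ne0$. Equivalently, the second derivative of the pressure with respect to the stretch, at constant entropy, is not zero.
\end{definition}

\subsection{Observables and statement of results}

Let $J$ be a polynomial in finitely many of the variables with $\bar J(\rho)=O(|\rho|^2)$. This says that $J$ is centered and orthogonal to the total conserved quantities. With $\vartheta_x$ denoting translation, define
\[
\kappa_N(\lambda,J)=\int_0^\infty e^{-\lambda t}\sum_x\big\langle(\vartheta_xJ)(t)\,J(0)\big\rangle\,dt .
\]
We write $\kappa(\lambda,J)=\lambda^{-\delta+o(1)}$ if both $\liminf_N\kappa_N$ and $\limsup_N\kappa_N$ have this form as $\lambda\downarrow0$. The stress, with its conserved part removed, is $J^{\rm s}=-\pi_0-\varpi_0$. Up to the bounded direct contribution of the noise, $\theta^{-1}\kappa(\lambda,J^{\rm s})$ is the Green--Kubo bulk viscosity.

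\begin{theorem}\label{thm:visc}
Suppose that $(\theta,\tau)$ is genuinely nonlinear, and that the isobar through this state has nonzero curvature there in the plane of mean stretch and mean energy. Then for every $\gamma>0$,
\[
\kappa(\lambda,J^{\rm s})=\lambda^{-2/5+o(1)} .
\]
For every $V$, both hypotheses hold for all $(\theta,\tau)$ outside a closed set of measure zero.
\end{theorem}

The condition on the isobar says that $J^{\rm s}_{00}\ne0$, which is the condition in \cite{MS}. The last assertion is proved in Appendix \ref{app}. The first is a special case of the following.

\begin{theorem}\label{thm:all}
Suppose that $(\theta,\tau)$ is genuinely nonlinear, and let $\gamma>0$.
\begin{enumerate}
\item If $J_{00}\ne0$, then $\kappa(\lambda,J)=\lambda^{-2/5+o(1)}$.
\item If $J_{00}=0$ and $(J_{++},J_{--})\ne(0,0)$, then $\kappa(\lambda,J)=\lambda^{-1/3+o(1)}$.
\item If $J_{00}=J_{++}=J_{--}=0$, then $\limsup_N\kappa_N(\lambda,J)\le\lambda^{-o(1)}$.
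\end{enumerate}
\end{theorem}

The upper bounds are proved in Section \ref{sec:upper} and the lower bounds in Section \ref{sec:lower}.

\remark By \eqref{eq:G}, the heat current $j^0$ falls under the second case. In the setting of Theorem \ref{thm:visc}, the ratio of viscosity to conductivity therefore diverges like $\lambda^{-1/15+o(1)}$.

\section{Tools and techniques}

We write $X\prec Y$ if $X\le C_\eps\lambda^{-\eps}Y$ for every $\eps>0$ and all small $\lambda$. A quantity is \emph{polylogarithmic} if it is at most a fixed power of $\log(1/\lambda)$. Constants may depend on that power and on $V,\theta,\tau,\gamma,J$.

\subsection{The resolvent}

The flow \eqref{eq:chain} is global and measure preserving, and $\cS$ is bounded and symmetric. So $F_N=(\lambda-\mathcal L)^{-1}\sum_x\vartheta_xJ$ satisfies
\[
N\kappa_N=\langle F_N(\lambda-\gamma\cS)F_N\rangle\le CN/\lambda .
\]
For fixed $\lambda$, take any subsequence along which $\kappa_N\to\kappa$ and $\langle F_Nu\rangle\to\Lambda(u)$ for all local $u\in L^2$. It suffices to estimate $\kappa$, uniformly in the subsequence. Put
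\[
\N=(1+\kappa)^{1/2},\qquad \dbl{u,v}=\sum_x\operatorname{Cov}(u,\vartheta_xv).
\]
The functional $\Lambda$ is translation invariant, $\Lambda(1)=0$ and $\Lambda(J)=\kappa$. Cauchy--Schwarz and the resolvent equation give
\begin{align}
|\Lambda(u)|&\le\N\lambda^{-1/2}\dbl{u,u}^{1/2},\label{eq:L1}\\
|\Lambda(u^{x,y}-u)|&\le C|x-y|\,\N\|u\|,\label{eq:L2}\\
|\Lambda(\A u)-\dbl{J,u}|&\le\N\dbl{u,(\lambda-\gamma\cS)u}^{1/2}.\label{eq:L3}
\end{align}
We use nothing else about the process.

\subsection{Fock space}

A \emph{state} is a list of $n\ge2$ particles, with types $a_i$ and wave numbers $k_i\in\R$ such that $\sum k_i=0$. Let $\F$ be the space of symmetric functions of the state, with norm
\[
\|g\|^2=\sum_n\frac1{n!}\sum_{a_1,\dots,a_n}\int|g_n|^2\,\frac{dk_1\cdots dk_{n-1}}{(2\pi)^{n-1}} .
\]
Its elements are Fourier transforms of translation invariant kernels $\check g_n$. We write $(\cdot,\cdot)$ for the bilinear pairing of these kernels. Put
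\[
K=\max(\lambda^{2/3},|k_1|,\dots,|k_n|).
\]
All test functions below have polylogarithmic $n$ and vanish for $K>\lambda^{-C}$. Powers of $n$ and sums over dyadic values of $K$ are therefore absorbed by $\prec$.

We describe operators by their action on the formal series
\[
g[\rho]=\sum_n\frac1{n!}\sum_{a_1,\dots,a_n}\int\check g_n\prod_i\rho_{a_i}(x_i)\,dx .
\]
With $D_a=\delta/\delta\rho_a(x)$ and $\partial=\partial_x$, define
\[
T=\sum_ac_a\int\rho_a\,\partial D_a,\qquad
A=\frac12\sum_{a,b,d}G^a_{bd}\int\big(\rho_b\rho_d\,\partial D_a+\rho_a\,\partial(D_bD_d)\big).
\]
Both are antisymmetric, and $T$ is multiplication by $i\sum_jc_{a_j}k_j$. The first part of $A$ consists of \emph{splittings} $a\to(b,d)$, which replace a wave number $k$ by $k_1$ and $k-k_1$. The second consists of \emph{mergers}, which do the opposite. Each carries a factor proportional to $k$. For any multiplier $\omega\ge0$, Cauchy--Schwarz gives
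\begin{align}
\|\omega^{1/2}Bg\|^2&\prec\sup\Big(k^2\int\omega\,dk_1\Big)\|g\|^2&&\text{for a splitting }B,\label{eq:split}\\
\|\omega^{1/2}Bg\|^2&\prec L\,\sup(k^2\omega)\,\|g\|^2&&\text{for a merger }B.\label{eq:merge}
\end{align}
The suprema run over the states that occur, and $L$ is the length of an interval containing one of the two merging wave numbers. Both bounds remain true with absolute values on all kernels.

\subsection{Outline and organization of the paper}

Proposition \ref{prop:red} turns $\Lambda$ into a functional $\Phi$ on $\F$ that nearly vanishes on the range of $T+A$ and satisfies $|\Phi(v)|\prec\|K^{-1}v\|$. This bound expresses relaxation at the diffusive rate $K^2$, and our task is to improve it.

Given $v$, we replace its particle of largest wave number by a conserved density $f$ that lives on a shorter length scale $\ell$. The density is transported by the sound field and has nonzero mean. Applying $A$ to the new vector therefore gives back $v$, up to errors at wave numbers of order $1/\ell$. These errors are estimated by the bound already known. Iterating gives the rate $K^{3/2}$ for sound and $K^{5/3}$ in general. For the lower bound we use these rates to show that a pair of heat modes relaxes no faster than $K^{5/3}$.

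Section \ref{sec:upper} proves the upper bound from two auxiliary propositions, whose proofs are in Section \ref{sec:aux}. Section \ref{sec:lower} proves the lower bound. Appendix \ref{app} contains the thermodynamic computations.

\section{Proof of upper bound}\label{sec:upper}

Let $w\in\F$ equal $J_{aa}$ on states consisting of two particles of the same type $a$ with $K\le1$, and let it vanish elsewhere. The following is proved in Section \ref{sec:red}.

\begin{prop}\label{prop:red}
There is a linear functional $\Phi$, which depends only on the restriction of its argument to $\{K\le1\}$, such that
\begin{align}
|\Phi(g)|&\prec\|(\lambda+K^2)^{-1/2}g\|,\label{eq:R1}\\
|\Phi((T+A)g)-\N^{-1}(w,g)|&\prec\|(\lambda+\min(K^2,K))^{1/2}g\|,\label{eq:R2}\\
\N&\prec1+|\Phi(w)|.\label{eq:R3}
\end{align}
\end{prop}

For $\sigma=\pm$, let $\F(\sigma,Q)$ be the set of states with $K\le Q$ in which every particle of type other than $\sigma$ has $|k|\le Q^{3/2}$. Since $\sum k_i=0$,
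\begin{equation}\label{eq:T}
|T|\le2cnQ^{3/2}\quad\text{on }\F(\sigma,Q).
\end{equation}
Let $M$ be the least $Q$ for which the state lies in $\F(+,Q)\cup\F(-,Q)$. If $K\le1$ then $K\le M\le K^{2/3}$. For $0\le s\le1/2$ consider the statement
\[
\mathrm H(s):\qquad|\Phi(v)|\prec\|K^{-1}M^{s/2}v\|\quad\text{for all }v .
\]

\begin{prop}\label{prop:H}
If $(\theta,\tau)$ is genuinely nonlinear, then $\mathrm H(1/2)$ holds.
\end{prop}

\begin{proof}[Proof of the upper bounds in Theorem \ref{thm:all}]
For two heat particles $M\le K^{2/3}$, and for two sound particles of the same type $M=K$. By \eqref{eq:R1} and $\mathrm H(1/2)$,
\[
|\Phi(w)|^2\prec J_{00}^2\int\frac{dk}{\lambda+|k|^{5/3}}+(J_{++}^2+J_{--}^2)\int\frac{dk}{\lambda+|k|^{3/2}} .
\]
The integrals are of order $\lambda^{-2/5}$ and $\lambda^{-1/3}$. Now apply \eqref{eq:R3}.
\end{proof}

The rest of this section proves Proposition \ref{prop:H}. The statement $\mathrm H(0)$ follows from \eqref{eq:R1}. Given $s$, put
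\begin{equation}\label{eq:omega}
z=2-\frac{2s}3,\qquad \beta=\min\Big(\frac32,\frac{8-2z}3\Big),\qquad
\omega=\min\Big(\frac{M^s}{K^2},\frac{K^{3-z}}{|T|^2}\Big)\1_{K\le1}.
\end{equation}
Note that $\omega\le K^{-z}\min(1,K^3/|T|^2)$.

\subsection{Non-resonant terms}

\begin{lemma}\label{lem:mod}
$\mathrm H(s)$ implies $|\Phi(v)|\prec\|\omega^{1/2}v\|$.
\end{lemma}

\begin{proof}
Let $v$ be supported where $Q/2<K\le Q\le1$ and the second term in the minimum defining $\omega$ is the smaller one. Put $U=T^{-1}v$. Then $(w,U)=0$, because $T=0$ on the support of $w$. Also $\lambda+K^2\le2Q^{3-z}$. By $\mathrm H(s)$, \eqref{eq:split} and \eqref{eq:merge},
\[
|\Phi(AU)|^2\prec\|K^{-z/2}AU\|^2\prec Q^{3-z}\|U\|^2 .
\]
Since $v=(T+A)U-AU$, the claim follows from \eqref{eq:R2}.
\end{proof}

\begin{lemma}\label{lem:nr}
Let $g$ be supported in $\F(\sigma,Q)$, and let $B$ be a splitting other than $\sigma\to(\sigma,\sigma)$. Then $\|\omega^{1/2}Bg\|^2\prec Q^\beta\|g\|^2$.
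\end{lemma}

\begin{proof}
By \eqref{eq:split} it suffices to bound $I=k^2\int\omega\,dk_1$ over outputs with $K\asymp K'\le1$. Here $|k|\le\min(Q,CK')$. We always have $I\le Ck^2K'^{1-z}\le C|k|$, which suffices if $|k|\le4nQ^{3/2}$. Otherwise the splitting particle has type $\sigma$. Let $b,d$ be the outgoing types.

If $b\ne d$, then $T/i$ is affine in $k_1$ with slope at least $c$ in absolute value. Hence $I\le Ck^2K'^{3/2-z}\le C|k|^{3/2}$.

If $b=d\ne\sigma$, then \eqref{eq:T} gives $|T|\ge c|k|/2$ on the output. Hence
\[
I\le C\min(k^2K'^{1-z},K'^{4-z})\le C|k|^{(8-2z)/3}.\qedhere
\]
\end{proof}

\subsection{A conserved density}

For a function $f_m$ on $\R^m$, let $\|f_m\|_\xi$ be the norm defined as in $\F$, but on the hyperplane $\sum k_i=\xi$. A sequence $f=(f_m)$ defines a field
\[
f(x)[\rho]=\sum_m\frac1{m!}\int\check f_m(y_1-x,\dots,y_m-x)\prod_i\rho(y_i)\,dy,
\]
and we write $f(\varphi)=\int\varphi(x)f(x)\,dx$. The following is proved in Section \ref{sec:lt}.

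\begin{prop}\label{prop:f}
For each $\ell\ge1$ there are continuous symmetric functions $f_m$, $m=0,2,4,\dots$, with $f_0=1$ and the following properties. Put $f^\circ=f-1$. For all $\xi$, all $Q>0$ and $0\le j<m$,
\begin{equation}\label{eq:low}
\|\1_{|k_1|,\dots,|k_j|\le Q}f_m\|_\xi^2\le C_j2^{-m}\ell(Q\ell)^j,\qquad
\|\1_{|k|_\infty\le Q}f^\circ\|_\xi^2\le C\ell(Q\ell)^3 .
\end{equation}
For $|\xi|\le1/\ell$ and $Q\ge1/\ell$,
\begin{equation}\label{eq:high}
\|\1_{|k|_\infty>Q}f^\circ\|_\xi^2\le C_\eps\ell(Q\ell)^{-3/2+\eps}.
\end{equation}
Finally, with $D=\delta/\delta\rho(y)$,
\begin{equation}\label{eq:cov}
\big(\rho(y)\,\partial_yD+\partial_yD^2\big)f(\varphi)=\varphi'(y)f(y).
\end{equation}
The last identity holds degree by degree, at each total wave number $|\xi|\le1/\ell$.
\end{prop}

Give the particles of $f$ the type $\sigma$. By \eqref{eq:cov}, every merger acting on $f$ can be traded for a splitting:
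\begin{equation}\label{eq:Af}
Af^\circ(\varphi)=\frac12\sum_dG^d_{\sigma\sigma}\int\rho_d(y)f(y)\varphi'(y)\,dy+A'f^\circ(\varphi).
\end{equation}
Here $A'$ is a linear combination of splittings $\sigma\to(b,d)$ with $(b,d)\ne(\sigma,\sigma)$.

\subsection{The iteration; proof of Proposition \ref{prop:H}}

\begin{lemma}\label{lem:step}
For $0\le s<1/2$, $\mathrm H(s)$ implies $\mathrm H(s')$ with $s'=(\beta-1)/(\beta-s)$.
\end{lemma}

For $s<1/2$ we have $1+s<\beta<2-s$, and so $s<s'<1/2$. The map $s\mapsto s'$ is continuous, so its iterates starting from $0$ tend to $1/2$. Since $M\ge\lambda^{2/3}$, Proposition \ref{prop:H} follows from the lemma.

\begin{proof}[Proof of Lemma \ref{lem:step}]
\emph{Reductions.} We may assume that $K_0/2<K\le K_0$ and $M_0/2<M\le M_0$ on the support of $v$, for dyadic $K_0\le M_0\le1$. We must show that
\[
|\Phi(v)|^2\prec K_0^{-2}M_0^{s'}\|v\|^2 .
\]
The factor on the right is at least $K_0^{-3/2}$. So \eqref{eq:R1} settles the case $K_0\le2\lambda^{2/3}$. Lemma \ref{lem:mod} settles the region $|T|\ge cK_0/4$, where $\omega\le C/K_0$. We therefore assume $|T|\le cK_0/4$.

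If a particle of largest $|k|$ has a sound type $\sigma$, then the minimum defining $M$ is attained by that $\sigma$. After splitting $v$ into four parts, we may thus assume that $v$ is supported in $\F(\sigma,M_0)$ and that every state contains a particle of a fixed type $a\in\{0,\sigma\}$ with $|k|>K_0/2$. By \eqref{eq:G} and genuine nonlinearity, $G^a_{\sigma\sigma}\ne0$.

Fix $\delta>0$ and put $\ell=\lambda^\delta M_0^{-1/(\beta-s)}$, so that $M_0\ell\le\lambda^\delta$. We prove the bound with an additional factor $\lambda^{-\delta}$. If $\ell<1$ it follows from $\mathrm H(0)$, so let $\ell\ge1$.

\emph{The test function.} Let $n_a\ge1$ count the particles of type $a$ with $|k|>K_0/2$, and let $D_a'$ be the part of $D_a$ that removes such a particle. Put $h(x)=\partial^{-1}D_a'(x)\,n_a^{-1}v$. Then
\begin{equation}\label{eq:h}
\int\rho_a\,\partial h=v,\qquad\|h\|\prec K_0^{-1}\|v\|,
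\end{equation}
where $\|h\|$ is the $L^2$ norm of the kernels of $h(0)$. The wave numbers in $h$, and their sum, are at most $K_0$ in absolute value. Define
\[
U=\int f^\circ(x)\,h(x)\,dx,\qquad \Sigma=\ell\|h\|^2,
\]
where the particles of $f$ have type $\sigma$.

In this definition we truncate $f$. We keep only the part with $m\le\log^2\lambda$, with $|k|_\infty\le\lambda^{-C}$, and with at most $C$ wave numbers in $[-K_0,K_0]$. Let $C=C(\delta)$ be large. By \eqref{eq:low}, \eqref{eq:high} and interpolation, the discarded part has norm $O(\lambda^{20})$ for $|\xi|\le1/\ell$, even with the weight $m^2(1+|k|_\infty)^{2/3}$. Its restriction to $|k|_\infty\le1$ has norm $O(\lambda^{20})$ for all $\xi$. So \eqref{eq:Af} remains true on $\{K\le1\}$ up to an error $O(\lambda^{10})$. This error has at most $C+2$ wave numbers in $[-K_0,K_0]$, because all the other terms do.

The kernel of a product is a sum over the ways of assigning its particles to the two factors. After the truncation, only $\prec1$ assignments contribute to $U$ or to any of the terms below. We may therefore estimate each assignment separately, and ignore the truncation error. Let $U^Q$, for $Q=2^i/\ell$, be the part of $U$ with $Q/2<K\le Q$; for $i=0$ let it be the part with $K\le1/\ell$. Then $U^Q$ is supported in $\F(\sigma,Q)$, and
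\begin{equation}\label{eq:U}
\|U^Q\|^2\prec(Q\ell)^{-3/2}\Sigma,\qquad\|\1_{K\le Q'}U\|^2\prec(Q'\ell)^3\Sigma\quad\text{for all }Q'.
\end{equation}
Since $U$ has at least three particles, $(w,U)=0$. By \eqref{eq:R2},
\[
|\Phi((T+A)U)|^2\prec\ell^{-3/2}\Sigma .
\]

\emph{The error terms.} The product rule and \eqref{eq:Af} give
\begin{equation}\label{eq:exp}
(T+A)U=\frac12\sum_dG^d_{\sigma\sigma}\int\rho_d\,\partial h+E_1+E_2+E_3+E_4 .
\end{equation}
We define the $E_i$ in turn and estimate them by Lemma \ref{lem:mod}.

The first is $E_1=TU$. On the support of $U$ we have $|T|\prec M_0^{3/2}$ and $M\le K\vee\ell^{-1}$. So \eqref{eq:U} gives
\[
|\Phi(E_1)|^2\prec M_0^3\ell^{2-s}\Sigma\le M_0\ell^{-s}\Sigma .
\]

The term $E_2$ collects the splittings other than $\sigma\to(\sigma,\sigma)$, acting on either factor. Lemma \ref{lem:nr}, applied to absolute values, and \eqref{eq:U} give $|\Phi(E_2)|^2\prec\ell^{-\beta}\Sigma$.

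The term $E_3$ consists of $\frac12\sum_dG^d_{\sigma\sigma}\int\rho_df^\circ\partial h$ and of the splitting $\sigma\to(\sigma,\sigma)$ acting on $h$. Each has a coefficient $O(K_0)$ and one new free wave number $k_1$. On outputs with $K\asymp Q\le1$, the weight $\omega$ is bounded by a function that does not depend on the wave numbers in $f^\circ$ and whose integral over $k_1$ is at most $CQ^{-1}(Q\vee\ell^{-1})^s$. If the new particles have type $\sigma$, this holds because $M\le K\vee\ell^{-1}$. Otherwise $T/i=(c_d-c_\sigma)k_1$ plus a function of the particles of $h$, and the integral is at most $CQ^{3/2-z}\le CQ^{s-1}$. By \eqref{eq:low},
\[
|\Phi(E_3)|^2\prec K_0^2\,\Sigma\,\sup_Q\,\min(1,(Q\ell)^3)\,Q^{-1}(Q\vee\ell^{-1})^s
\le K_0^2\ell^{1-s}\Sigma\le M_0\ell^{-s}\Sigma .
\]

The term $E_4$ collects the mergers that involve at least one particle of $h$. We apply \eqref{eq:merge} to $U^Q$ with $L=2K_0$. If the outgoing particle has type $\sigma$ or $|k|\le4nQ^{3/2}$, then $M\prec Q$ and $k^2\omega\prec Q^s$. Otherwise $|T|\ge c|k|/2$ by \eqref{eq:T}, and $k^2\omega\le C\min(Q,1)\le CQ^s$. By \eqref{eq:U},
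\[
|\Phi(E_4)|^2\prec K_0\ell^{-s}\Sigma .
\]

\emph{Conclusion.} By \eqref{eq:h}, the term $d=a$ in \eqref{eq:exp} is a nonzero multiple of $v$. The terms $d\ne a$ have norm $\prec\|v\|$. They are supported in $|T|\ge cK_0/4$, since the type of a particle with $|k|>K_0/2$ has changed. Altogether,
\[
|\Phi(v)|^2\prec K_0^{-2}\big(\ell^{1-\beta}+M_0\ell^{1-s}+K_0\big)\|v\|^2\le3\lambda^{-\delta}K_0^{-2}M_0^{s'}\|v\|^2 .\qedhere
\]
\end{proof}

\section{Proofs of auxiliary results}\label{sec:aux}

\subsection{Reflected Brownian motion; proof of Proposition \ref{prop:f}}\label{sec:lt}

It suffices to treat $\ell=1$. The general case follows on replacing $f_m(k)$ by $\ell^{m/2}f_m(\ell k)$.

\emph{Construction.} Let $B,B'$ be independent two-sided standard Brownian motions, and put $W=B+B'$. Let $X$ be the stationary Skorokhod reflection of $W$ in $[0,\alpha]$:
\[
dX=dW+dL^0-dL^\alpha,\qquad\nu_\alpha:=dL^0+dL^\alpha .
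\]
All solutions coalesce once $W$ has oscillated by $\alpha$, so $X$ is a function of the increments of $W$. Put $\nu=(2\nu_1-\nu_2)/3$, and let $f(\varphi)[\rho]$ be the mean of $\nu(\varphi)$ when $W$ is given the drift $\rho$. By the Cameron--Martin formula, the kernels of $f(\varphi)$ are the Wiener chaos kernels $Y_m$ of
\[
Y=\E[\nu(\varphi)\mid B].
\]
By stationarity $\hat Y_m(k)=\hat\varphi(\sum k_i)f_m(k)$ for functions $f_m$. The symmetry $W\mapsto-W$ shows that the odd kernels vanish.

With constant drift $t$, the stationary density of $X$ is proportional to $e^{tx}$. The measure $\nu_\alpha$ then has mean density
\[
t\coth(\alpha t/2)=\frac2\alpha+\frac{\alpha t^2}6+O(t^4).
\]
Hence $f_0=1$, and the mean density of $\nu$ has no $t^2$ term.

\emph{Proof of \eqref{eq:low}.} Let $|\varphi|\le1$ be supported in $[-1,1]$. Because $W$ has variance $2$,
\[
\E|\nu(\varphi)|^2=\sum_m\frac{2^m}{m!}\|Y_m\|_{L^2}^2 .
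\]
The variable $\nu(\varphi)$ has all moments, and solutions started at time $-R$ coalesce by time $-1$ with probability at least $1-Ce^{-R/C}$. Therefore
\begin{equation}\label{eq:loc}
\sum_m\frac{2^m}{m!}\|\1_{|y|_\infty>R}Y_m\|^2_{L^2}\le Ce^{-R/C}.
\end{equation}
If $u$ is supported in $[-R,R]^m$ and $j<m$, then
\begin{equation}\label{eq:bern}
m!\,\|\1_{|k_1|,\dots,|k_j|\le Q}\hat u\|_\xi^2\le CR\,(CRQ)^j\|u\|_{L^2}^2 .
\end{equation}
To see this, use the coordinates $y_m$ and $y_i-y_m$. Apply Cauchy--Schwarz in $y_m$ and in the first $j$ differences, and Plancherel's theorem in the others.

Take $\varphi$ to be a fixed bump function modulated at frequency $\xi$, and sum \eqref{eq:bern} over dyadic $R$ using \eqref{eq:loc}. This gives the first bound in \eqref{eq:low}. By \eqref{eq:loc}, $\|Y_m\|_{L^1}\le C^mm!$ and each $f_m$ is Lipschitz. In particular the series for $f(\varphi)[\rho]$ converges for small constant $\rho$, and so $f_2(0,0)=0$. This gives the second bound in \eqref{eq:low} for $m=2$. For $m\ge4$ take $j=3$ in the first.

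\emph{Proof of \eqref{eq:high}.} We use the following classical estimate \cite{Sp,DeB}. A planar Brownian motion started within distance $\eta$ of the vertex of a wedge of angle $\Theta$ stays in the wedge until time $t$ with probability at most $C(\eta^2/t)^{\pi/(2\Theta)}$.

Fix a smooth $\varphi\ge0$ supported in $[-1,1]$ and not identically zero. Let $\mathsf D_yY$ be the Malliavin derivative of $Y$. We claim that for small $\delta>0$ and almost every $y$,
\begin{equation}\label{eq:mall}
\E|\mathsf D_{y+\delta}Y-\mathsf D_yY|^2\le C_\eps\delta^{3/2-\eps}.
\end{equation}
It suffices to treat $\nu_\alpha$ for $\alpha=1,2$. Write $\nu_\alpha(\varphi)=-\int\varphi'(x)\nu_\alpha([x_0,x])\,dx$ with $x_0<\min(y,-1)$.

Divide the visits of $X$ to the boundary up to time $x$ into maximal runs of visits to the same endpoint. Call the last visit of each run a turning time. Between consecutive turning times $t<t'$, the measure $\nu_\alpha$ has mass $|W_{t'}-W_t|-\alpha$. Almost surely each turning time is the unique extremum of $W$ over its run, and the runs are stable under small uniform perturbations of $W$. So the derivative of $\nu_\alpha([x_0,x])$ with respect to the path $W$ is a sum of atoms of size at most $2$ at the turning times. The number of runs has all moments, which justifies differentiating under the expectation.

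Let $N_x$ be the number of turning times in $I=[y,y+\delta]$. Let $\tilde N_x$ be the same quantity for $\tilde W=B+B''$, with $B''$ a further independent Brownian motion. The left side of \eqref{eq:mall} is at most
\[
C\int_{-1}^1\int_{-1}^1\E[N_x\tilde N_{\tilde x}]\,dx\,d\tilde x .
\]
Outside an event of probability $O(\delta^{10})$, both paths oscillate by less than $\eta=\delta^{1/2-\eps}$ on $I$, and by less than $1$ within distance $\delta^\eps$ of $I$. Then $N_x,\tilde N_{\tilde x}\le1$. At a turning time $t$, the path stays on one side of $W_t$, in both directions of time, until it has moved by $\alpha$ or time $x$ is reached.

So if $N_x\tilde N_{\tilde x}=1$, then for some choice of signs the increments of $(\pm W,\pm\tilde W)$ from the endpoints of $I$ stay in $(-\infty,\eta]^2$. They do so for time $\delta^\eps$ to the left of $I$, and for time $\delta^\eps$ or until $x\wedge\tilde x$ to the right. These two events are independent. The two coordinates have correlation $\pm1/2$, so the quadrant corresponds to a wedge of angle $2\pi/3$ or $\pi/3$. The wedge exponent is therefore at least $3/4$, and
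\[
\E[N_x\tilde N_{\tilde x}]\le C\delta^{3/2-C\eps}\big(1+|x\wedge\tilde x-y|^{-3/4}\big).
\]
Integration gives \eqref{eq:mall}.

Let $\Delta_\delta$ be the difference with step $\delta$ in the first variable. Integrate \eqref{eq:mall} over $|y|\le\log^2\delta$, and apply \eqref{eq:loc} and \eqref{eq:bern} with $j=0$ to $\Delta_\delta Y_m$. Since $|\hat\varphi|$ is bounded below on $[-1,1]$, we obtain
\[
\sum_mm\,\|(e^{ik_1\delta}-1)f_m\|_\xi^2\le C_\eps\delta^{3/2-\eps},\qquad|\xi|\le1 .
\]
Averaging over $\delta\in[0,1/Q]$ gives \eqref{eq:high}.

\emph{Proof of \eqref{eq:cov}.} The identity is linear, so we prove it for $\nu_\alpha$. Let $\rho$ and $\varphi$ be smooth and compactly supported. Let $g(y,r)$ be the smooth solution of
\[
g_y+g_{rr}+\rho(y)g_r=0,\qquad g_r(y,0)=-\varphi(y),\quad g_r(y,\alpha)=\varphi(y),
\]
that vanishes for large $y$. Take expectations under the drift $\rho$. By It\^o's formula, $g_r(y,X_y)$ is the integrand in the martingale representation of $\nu_\alpha(\varphi)$. Girsanov's theorem then gives
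\[
D(y)f(\varphi)=\E g_r(y,X_y).
\]
Let $P_{y',y}$ be the transition operator of $X$. For $y'<y$, the same argument gives
\[
D(y')D(y)f(\varphi)=\E\big[(\partial_rP_{y',y}g_r(y,\cdot))(X_{y'})\big].
\]
The function $\partial_rP_{y',y}g_r$ solves the backward equation with Dirichlet boundary conditions and terminal value $g_{rr}$. It is bounded, and it tends to $g_{rr}$ in the interior as $y'\uparrow y$. So the second derivative kernel is continuous, and $D(y)^2f(\varphi)=\E g_{rr}(y,X_y)$.

By the equation for $g$, the left side of \eqref{eq:cov} equals
\[
\rho\,\partial_y\E g_r+\partial_y\E g_{rr}=-\partial_y\E g_y-\rho'\,\E g_r .
\]
The function $g_y$ solves the same boundary problem, with right side $-\rho'g_r$ and with $\varphi'$ in place of $\varphi$. It\^o's formula gives $\partial_y\E g_y=-\rho'\E g_r-\varphi'(y)f(y)$, which proves \eqref{eq:cov} for smooth $\rho$.

Interpolating between \eqref{eq:mall} and \eqref{eq:loc} shows that the series for the second derivative kernel converges in $H^{2/3}(\R^2)$. So the diagonal trace may be taken term by term, and the identity holds in each degree. By continuity and \eqref{eq:high}, it holds at each $|\xi|\le1$. \qed

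\subsection{Local equilibrium}

The noise moves only the momenta. In this subsection we show that $\Lambda$ nevertheless sees a local function only through the second-order Taylor polynomial of its Gibbs mean.

Call a function on $\R$ \emph{tame} if it is smooth and all its derivatives grow at most polynomially. Local functions will be finite sums of products of tame functions of single stretches and polynomials in single momenta. Fix finitely many orthonormal tame functions of $r$, including $1$ and a multiple of $\pi$, and finitely many normalized Hermite polynomials in $p$. A \emph{monomial} is a product of polylogarithmically many such nonconstant factors in distinct variables, and $\cP$ is the span of the monomials. All estimates are claimed for every such choice, so we may enlarge the choice finitely many times.

A distance is \emph{short} if it is polylogarithmic. A family of numbers is $\cO(D)$ if its $\ell^2$ norm is $\prec D$. Families are indexed modulo translations, and sums over $n$ labelled factors carry the weight $1/n!$.

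The operator $\A$ is a sum of the antisymmetric vector fields $\pm(p\,\partial_r-\pi\,\partial_p)$ over adjacent pairs of variables. Its matrix between monomials has bounded entries, and each row and column has $\prec1$ nonzero entries. Together with \eqref{eq:L3} this gives
\begin{equation}\label{eq:AP}
\|\A u\|\prec\|u\|,\qquad|\Lambda(\A u)|\prec\N\dbl{u,u}^{1/2}\qquad(u\in\cP).
\end{equation}
If every monomial of $u$ has a factor within distance $L\geq 1$ of the origin, then $\dbl{u,u}\prec L\|u\|^2$.

\begin{lemma}\label{lem:pi}
If $y-x>0$ is short and $h\in\cP$ does not depend on $r_x,r_y$, then
\[
|\Lambda((\pi_y-\pi_x)h)|\prec\N\|h\|.
\]
\end{lemma}

\begin{proof}
Suppose that the claim holds with $D$ in place of $\N$. By \eqref{eq:L1} it holds with $D=\lambda^{-1/2}\N$. Let $L=\lambda^{-\delta}$. We show that it then holds with
\[
D'=L\N+L^{-1/2}D .
\]
Iterating $O(1/\delta)$ times and letting $\delta\to0$ proves the lemma. Put $\Delta_t=\pi_t-\pi_{t-1}=\A p_t$.

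\emph{Step 1.} Let $t\notin[x-1,y+2]$, and suppose that $h$ also does not depend on the sites $t-1,t$. We claim that
\begin{equation}\label{eq:jump}
\big|\Lambda\big((\pi_y-\pi_x-(y-x)\Delta_t)h\big)\big|\prec|t-x|\,\N\|h\|.
\end{equation}
For each monomial, exchange the momenta in $(x,y]$ with those in a disjoint block at short distance that avoids $t$ and carries no factor. There are $\prec1$ possible blocks. So by \eqref{eq:L2} we may assume that $h$ does not depend on $p_{x+1},\dots,p_y$.

Put $P=\sum_{x<i\le y}(p_i-p_t)$. The function in \eqref{eq:jump} is $\A(Ph)-P\A h$, and the first term is controlled by \eqref{eq:AP}. Moreover
\[
\A h=\sum_{x<i<y}(p_{i+1}-p_i)\partial_{r_i}h+h',
\]
where $h'$ does not depend on $p_{x+1},\dots,p_y,p_t$. Thus $P\A h$ is a sum of terms that are odd under an exchange $(i,i+1)$ or $(i,t)$, and \eqref{eq:L2} gives \eqref{eq:jump}.

\emph{Step 2.} Suppose that every monomial of $h$ has a factor at short distance from $x$. We show that the bound holds with $D'$. Distribute each monomial evenly over those $t\in[x+L/2,x+L]$ that are admissible for it in Step 1. This gives $h=\sum_th_t$ with $\sum\|h_t\|^2\le C\|h\|^2/L$ and $\sum\|h_t\|\le C\|h\|$. By \eqref{eq:jump} it remains to bound $\Lambda(\Delta_0\sum_t\vartheta_{-t}h_t)$. By our assumption, a given monomial occurs in $\vartheta_{-t}h_t$ for only $\prec1$ values of $t$. So this term is $\prec DL^{-1/2}\|h\|$.

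\emph{Step 3.} By \eqref{eq:jump} it remains to show that the family $\Lambda(\Delta_{x_0}\mathfrak m)$ is $\cO(D')$, where $\mathfrak m$ runs over monomials with no factor within distance $2$ of $x_0$. Write $\mathfrak m=h_0\prod_{i=1}^mH_i(p_{x_i})$, where $h_0$ depends only on stretches, and let $H_0$ be the linear Hermite polynomial.

We first separate the factors. Let $\iota$ be the increasing bijection from $\Z$ onto the set of sites at distance at least $3$ from those of $h_0$, normalized to be the identity far to the left. For $\bx\in\Z^{m+1}$ put
\[
x_i^*=\iota(x_i+3\operatorname{rk}_i),
\]
where $\operatorname{rk}_i$ is the rank of $x_i$ and ties are broken by the label. This map is injective and moves each point a short distance. A unit step of $x_j$ changes $\bx^*$ by one step along $\iota(\Z)$ and by a sequence of exchanges of consecutive points. The rearrangements below have $\prec1$ stages, and the configuration at a given stage determines the initial one up to $\prec1$ choices. So their $\ell^2$ costs may be added. By \eqref{eq:L2} and \eqref{eq:jump}, moving the factors from $\bx$ to $\bx^*$, starting from the right, costs $\cO(\N)$.

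Let $I\ni0$ be the set of $i$ for which $H_i$ is linear. For $i\in I$ put
\[
\Pi_i(\bx)=\Lambda\Big(h_0\,\pi_{x_i^*}\prod_{j\ne i}H_j(p_{x_j^*})\Big),
\]
and let $\nabla_j$ be the backward difference in $x_j$. We claim that
\begin{gather}
\nabla_i\Pi_i=\Lambda\Big(h_0\,\Delta_{x_i^*}\prod_{j\ne i}H_j(p_{x_j^*})\Big)+\cO(D'),\label{eq:K1}\\
\nabla_j\Pi_i=\cO(D')\quad(j\ne i),\qquad\sum_{i\in I}\nabla_i\Pi_i=\cO(D').\label{eq:K2}
\end{gather}
In \eqref{eq:K1} there is exact equality unless another factor is at short distance from $x_i^*$, and in that case both terms are covered by Step 2 and \eqref{eq:L2}. A step of $x_j$ with $j\neq i$ moves the factor $\pi$ only if $|x_i-x_j|\le1$, so the same two estimates give the first claim in \eqref{eq:K2}.

For the second claim, apply \eqref{eq:AP} to $h_0\prod_jH_j(p_{x_j^*})$. The terms in which $\A$ acts on $h_0$ are odd under an exchange. If $\A$ acts on $H_j$ with $j\notin I$, it produces $\Delta_{x_j^*}$ next to the nonconstant Hermite polynomial $H_j'$, and Step 2 applies. The remaining terms are those in \eqref{eq:K1}.

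Now take Fourier transforms in $\bx$, and let $d_j$ be the symbol of $\nabla_j$. At each frequency choose $i\in I$ with $|d_i|$ maximal. Then
\[
|d_j\hat\Pi_j|\le|d_i\hat\Pi_j|\quad(j\in I,\ j\ne i),\qquad
|d_i\hat\Pi_i|\le\Big|\sum_{j\in I}d_j\hat\Pi_j\Big|+\sum_{j\in I,\,j\ne i}|d_i\hat\Pi_j| .
\]
So \eqref{eq:K2} gives $\nabla_0\Pi_0=\cO(D')$, and \eqref{eq:K1} completes the proof.
\end{proof}

\begin{prop}\label{prop:le}
Let $\chi$ be a local function with $\bar\chi(\rho)=O(|\rho|^3)$, and let $m\ge0$. There is an $R$ such that
\begin{equation}\label{eq:le}
|\Lambda(\chi h)|\prec\N\|h\|
\end{equation}
for every $h\in\cP$ that does not depend on the sites of $\chi$ and whose monomials have at most $m$ factors in $[-R,R]$.
\end{prop}

\begin{proof}
It suffices to treat $m=0$. The general case follows by induction, on absorbing into $\chi$ the factors of $h$ that lie near the origin.

Call $\chi$ \emph{null} if $\bar\chi=O(|\rho|^3)$ and \eqref{eq:le} holds with $m=0$ for some $R$. Functions that are odd under an exchange of two momenta are null by \eqref{eq:L2}. If $\chi$ is null, then so is $\A\chi$, by \eqref{eq:AP} and the identity $(\A\chi)h=\A(\chi h)-\chi\A h$.

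Let $\mathcal Q$ be the space of local functions modulo null functions. Let $\mathsf m_k$ and $\mathsf t$ denote multiplication by $p_x^k$ and by $\pi_x$, where the variable used does not occur in the function. By \eqref{eq:L2} and Lemma \ref{lem:pi} the choice of $x$ is immaterial, so these are commuting operators on $\mathcal Q$. Let $\mathcal I$ be the ideal generated by $\mathsf m_1$, $\mathsf m_2-\theta$ and $\mathsf t$ in the polynomial algebra of these three operators.

\emph{We have $\mathcal I^3\mathcal Q=0$.} Consider a monomial multiplied by three factors taken from $p$, $p^2-\theta$, $\pi$, at three further fixed sites. Keep the third in place. Let the first two range over two disjoint bi-infinite sequences of unoccupied sites with short gaps. The values of $\Lambda$ form a function $u$ on $\Z^2$, and by Fourier transformation
\begin{equation}\label{eq:trace}
|u(0)|^2\le C\log(1/\lambda)\big(\lambda\|u\|^2+\|\nabla u\|^2\big).
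\end{equation}
Summed over the monomials, the right side is $\prec\N^2$ by \eqref{eq:L1}, \eqref{eq:L2} and Lemma \ref{lem:pi}.

\emph{Stretches.} Put $\mathsf v=\mathsf m_2-\mathsf m_1^2$, and let $F$ be a local function of the stretches. The function
\[
\A\big((p_{x+1}-p_x)F\big)=(\pi_{x+1}-2\pi_x+\pi_{x-1})F+(p_{x+1}-p_x)\sum_y(p_{y+1}-p_y)\partial_{r_y}F
\]
is null. In $\mathcal Q$ it is the second difference in $x$ of $(\pi_x-\mathsf v\partial_{r_x})F$. The latter expression equals $\mathsf tF$ for all $x$ far to the left. Therefore
\begin{equation}\label{eq:stein}
(\pi_x-\mathsf v\,\partial_{r_x})F=\mathsf tF\quad\text{in }\mathcal Q,\text{ for all }x .
\end{equation}
Every centered tame function $g$ equals $\pi F-\theta F'$, where
\[
F(r)=\theta^{-1}e^{(V(r)-\tau r)/\theta}\int_r^\infty g(r')e^{-(V(r')-\tau r')/\theta}\,dr'
\]
is tame. So by \eqref{eq:stein}, every centered local function of the stretches lies in $\mathcal I\mathcal Q$.

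\emph{Momenta.} The null function $\frac12\A((p_1^k-p_0^k)r_0)$ equals
\[
(\mathsf m_{k+1}-\mathsf m_k\mathsf m_1)1-k\,\mathsf m_{k-1}(\pi_0-\mathsf t)r_0
\]
in $\mathcal Q$, and $(\pi_0-\mathsf t)r_0=\mathsf v1$ by \eqref{eq:stein}. This relation can be placed far from any given local function. Hence $\mathsf m_{k+1}=\mathsf m_k\mathsf m_1+k\,\mathsf m_{k-1}\mathsf v$, and every $\mathsf m_k$ is a polynomial in $\mathsf m_1$ and $\mathsf m_2$.

It follows that $\mathcal Q=\R1+\mathcal I\mathcal Q$. Iterating three times, every $\chi$ equals in $\mathcal Q$ a polynomial of degree at most two in $\mathsf m_1,\mathsf m_2-\theta,\mathsf t$, applied to $1$. The Gibbs means of $p$, $p^2-\theta$ and $\pi$ are local coordinates near $\rho=0$. So if $\bar\chi=O(|\rho|^3)$, this polynomial is zero.
\end{proof}

\subsection{Reduction to Fock space; proof of Proposition \ref{prop:red}}\label{sec:red}

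We first work on the lattice. A configuration $\bx$ is a list of $n$ sites with types, taken modulo translations, and $\zeta_\bx=\prod_i\zeta^{a_i}_{x_i}$. For a symmetric function $g$ of the configuration put
\[
\|g\|_1^2=\lambda\|g\|^2+\sum_i\|\nabla_ig\|^2 .
\]
We shall apply Proposition \ref{prop:le}, with $m=10$, to a finite list of local functions that does not depend on $R$. Let $R$ be larger than all the resulting radii and the range of $J$. Call $\bx$ \emph{crowded} if at least two pairs of its particles are within distance $R$. Applying \eqref{eq:trace} to one particle from each pair gives
\begin{equation}\label{eq:crowd}
\|\1_{\rm crowded}\,g\|\prec\|g\|_1 .
\end{equation}

\emph{Step 1: the kernel of $\Lambda$.} Put $x_i^*=x_i+R\operatorname{rk}_i$, and let $F(\bx)$ be the symmetrization of $\Lambda(\zeta_{\bx^*})$. A unit step of $\bx$ changes $\bx^*$ by a unit step and by exchanges of consecutive particles. Each exchange can be carried out by bringing the two particles together, swapping them and separating them. Apply Proposition \ref{prop:le} to $\zeta^a_0-\zeta^a_1$ and to $\zeta_0^a\zeta_1^b-\zeta_1^a\zeta_0^b$. With \eqref{eq:L1} we obtain
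\begin{equation}\label{eq:F1}
\|F\|_1\prec\N .
\end{equation}
The same moves give $F(\bx)=\Lambda(\zeta_\bx)+\cO(\N)$ on configurations with distinct sites and boundedly many pairs within distance $R$.

Now let $\chi$ be a centered function from our list, with $-1$ and $0$ counted among its sites. Apply Proposition \ref{prop:le} to $\chi-\sum_b\chi_b\zeta_0^b-\frac12\sum_{b,d}\chi_{bd}\zeta_{-1}^b\zeta_0^d$. This gives
\begin{equation}\label{eq:jet}
\Lambda(\vartheta_x\chi\cdot\zeta_\by)=\sum_b\chi_bF(x^b,\by)+\frac12\sum_{b,d}\chi_{bd}F(x^b,x^d,\by)+\cO(\N).
\end{equation}
Here $x^b$ is a particle of type $b$ at $x$, the sites of $\by$ are distinct and avoid those of $\vartheta_x\chi$, and $(x,\by)$ has at most two pairs within distance $R$.

\emph{Step 2: test functions.} Put $s_{abd}=\langle\zeta^a\zeta^b\zeta^d\rangle$ and
\[
\psi^{bd}_{xy}=\zeta^b_x\zeta^d_y-\1_{x=y}\Big(\delta_{bd}+\sum_as_{abd}\zeta_x^a\Big).
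\]
This is the second derivative, in $\rho_b(x)$ and $\rho_d(y)$, of the density of the Gibbs measure with site-dependent means $\rho(x)$. The Gibbs mean of $\psi_{xx}^{bd}$ is $O(|\rho|^2)$.

Let $\psi_\bx=\zeta_\bx$ if the sites are distinct. If exactly two particles share a site $x$, replace their two factors by $\psi_{xx}$. In all other cases put $\psi_\bx=0$. For finitely supported $g$ define $\Psi g=\sum_n\frac1{n!}\sum_\bx g(\bx)\psi_\bx$.

The sums $\zeta_0^b+\zeta_1^b$ and $\sum_{x,y\in\{0,1\}}\psi^{bd}_{xy}$ are invariant under the exchange of $p_0$ and $p_1$. So this exchange changes $\sum_x\vartheta_x\Psi g$ only through gradients and crowded values of $g$. Also $\sum_{x,y}\langle J\psi^{bd}_{xy}\rangle=J_{bd}$, and for $n\ge3$ only crowded configurations are correlated with $J$. By \eqref{eq:L3} and \eqref{eq:crowd},
\begin{equation}\label{eq:test}
\Big|\Lambda(\A\Psi g)-\frac12\sum_{b,d}J_{bd}\,g(0^b,0^d)\Big|\prec\N\|g\|_1 .
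\end{equation}

\emph{Step 3: two particles.} Write $\nabla^*_xu=u(x)-u(x+1)$, and put
\begin{gather*}
q_x^{bd}=j_x^b(\zeta_x^d-\zeta_{x+1}^d),\qquad
j^{bd}_{xy}=j_x^b\zeta_y^d-\1_{y=x}q_x^{bd}-\1_{y=x-1}q_x^{db},\\
m_x^{bd}=q_x^{bd}+q_x^{db}-\sum_as_{abd}j_x^a .
\end{gather*}
The product rule gives the exact identity
\begin{equation}\label{eq:pair}
\A\psi^{bd}_{xy}=\nabla_x^*j^{bd}_{xy}+\nabla_y^*j^{db}_{yx}+\1_{x=y}\nabla_x^*m_x^{bd}.
\end{equation}
In any Gibbs measure, $q_x^{bd}$ has mean $\operatorname{Cov}(j_x^b,\zeta_x^d)$. Since $\A(\zeta^d_{x-1}\zeta_x^b)$ has mean zero, $q_x^{db}$ has mean $\operatorname{Cov}(j_x^b,\zeta_{x-1}^d)$. Hence $j^{bd}_{xy}$ has Gibbs mean $\bar j^b(\rho)\rho_d$ for all $x$ and $y$.

It also follows that $q^{bd}+q^{db}$ has mean $\partial\bar j^b/\partial\mu_d$, where $\mu_d$ is the chemical potential conjugate to $\zeta^d$. This is symmetric in $b$ and $d$. Its derivative in $\mu_a$ at $0$ is therefore
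\[
\partial_{\mu_b}\partial_{\mu_d}\bar j^a=G^a_{bd}+c_as_{abd}.
\]
So the linear part of $\bar m^{bd}(\rho)$ is $\sum_aG^a_{bd}\rho_a$. We center $m^{bd}$, which does not affect \eqref{eq:pair}.

\emph{Step 4: many particles.} Let $\bx$ not be crowded. By the product rule and \eqref{eq:pair},
\begin{equation}\label{eq:div}
\Lambda(\A\psi_\bx)=\sum_i\nabla_i^*\mathcal J_i(\bx)+\sum_{k<l}\1_{x_k=x_l}\nabla_{kl}^*\mathcal M_{kl}(\bx).
\end{equation}
Here $\nabla_{kl}^*$ moves the particles $k$ and $l$ together. The quantities $\mathcal J_i$ and $\mathcal M_{kl}$ are the values of $\Lambda$ when the corresponding factor of $\psi_\bx$ is replaced by $j$ or by $m$. If a factor $\psi_{xx}$ remains, we first replace it, using Proposition \ref{prop:le}, by a combination of the $\zeta^b_{x-1}\zeta^d_x$. Then \eqref{eq:jet}, \eqref{eq:F1} and \eqref{eq:crowd} give
\begin{align*}
\mathcal J_i&=c_{a_i}F(\bx)+\frac12\sum_{b,d}G^{a_i}_{bd}F(x_i^b,x_i^d,\bx\setminus i)
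+\sum_{k<l;\ k,l\ne i}\1_{x_k=x_l}\mathcal R_{kl}+\cO(\N),\\
\mathcal M_{kl}&=\sum_aG^a_{a_ka_l}F(x_k^a,\bx\setminus\{k,l\})+\mathcal R_{kl}+\cO(\N).
\end{align*}
Each $\mathcal R_{kl}$ denotes a linear combination, with bounded coefficients depending only on the types, of the values $F(\bx)$ with the types of $k$ and $l$ changed.

Where $\mathcal J_i$ and $\mathcal M_{kl}$ are not yet defined, define them by these formulas with zero remainder. On crowded configurations both sides of \eqref{eq:div} are $\cO(\N)$, by \eqref{eq:AP} and \eqref{eq:F1}. By \eqref{eq:crowd} we may therefore pair \eqref{eq:div} with $g$ over all configurations, at a cost $\prec\N\|g\|_1$. After summation by parts, the remainders $\cO(\N)$ cost the same.

The terms $\mathcal R_{kl}$ pair the restrictions of $F$ and $g$ to $\{x_k=x_l\}$, with one difference operator tangent to this hyperplane. Let $\xi$ be the frequency dual to that difference. Cauchy--Schwarz in the normal frequency $k$ gives
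\[
|\xi|\,\Big|\int\hat g\,dk\Big|^2\le C\int(\xi^2+k^2)|\hat g|^2\,dk,
\]
and likewise for $F$. So these terms are $\prec\|F\|_1\|g\|_1$.

The terms that remain sum to $(F,(T+A)g)$, with $\partial$ replaced by the backward difference. Thus \eqref{eq:test} holds with this expression in place of $\Lambda(\A\Psi g)$, and it extends to all $g\in\ell^2$.

\emph{Step 5: removing the lattice.} An element of $\F$ supported in $\{K\le1\}$ is the Fourier transform of a lattice function. The symbol of the backward difference is $ik+O(k^2)$. By \eqref{eq:split}, \eqref{eq:merge} and \eqref{eq:F1}, the terms $O(k^2)$ and the outputs with $K>1$ contribute $\prec\N\|Kg\|$. So we may regard $F$ as an element of $\F$ supported in $\{K\le1\}$.

Let $w'$ equal $J_{bd}$ on two-particle states with $b\ne d$ and $K\le1$. We have shown that
\begin{equation}\label{eq:almost}
|(F,(T+A)g)-(w+w',g)|\prec\N\|(\lambda+\min(K^2,K))^{1/2}g\|
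\end{equation}
for $g$ supported in $\{K\le1\}$. For $g$ supported in $\{K>1\}$ this follows directly from \eqref{eq:split} and \eqref{eq:merge}. Moreover \eqref{eq:jet}, with $\chi=J$, gives $|\kappa-(F,w+w')|\prec\N$.

To remove $w'$, put $\Gamma=\1_{|k|\ge\lambda}T^{-1}w'$. Then $|\Gamma|\le C/|k|$, and $A\Gamma$ is a bounded function of three particles. Hence
\[
\|(\lambda+K^2)^{1/2}\Gamma\|+|(w',\Gamma)|+\big\|\1_{K\le\lambda^{-C}}(\lambda+\min(K^2,K))^{-1/2}\big((T+A)\Gamma-w'\big)\big\|\prec1 .
\]
Define $\Phi(g)=\N^{-1}(F+\Gamma,g)$. Then \eqref{eq:R1} follows from \eqref{eq:F1}, and \eqref{eq:R2} follows from \eqref{eq:almost} and the antisymmetry of $T+A$. Taking $g=\Gamma$ in \eqref{eq:almost} shows that $|(F,w')|\prec\N$. Since $(\Gamma,w)=0$, we get $\N^2=1+\kappa\prec\N(1+|\Phi(w)|)$, which is \eqref{eq:R3}. \qed

\section{Lower bound}\label{sec:lower}

By Proposition \ref{prop:H}, Lemmas \ref{lem:mod} and \ref{lem:nr} are available with $s=1/2$, $z=5/3$ and $\beta=3/2$. In each case we apply \eqref{eq:R2} to a test function with $Tg=0$.

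\subsection{Two heat modes}

Let $J_{00}\ne0$. Put $q=\lambda^{3/5}$ and $Q=q^{2/3}$. Let $g$ be the indicator of the states of two heat particles with $q/2<|k|\le q$, normalized so that $\|g\|=1$. Then $|(w,g)|\asymp q^{1/2}$. We claim that
\begin{equation}\label{eq:heat}
|\Phi(Ag)|^2\prec q^{5/3}.
\end{equation}
Given this, \eqref{eq:R2} yields $\N^{-2}q\prec\lambda+q^{5/3}=2\lambda$. That is, $\lambda^{-2/5}\prec\N^2$, which is the lower bound in the first case of Theorem \ref{thm:all}.

By \eqref{eq:G}, $Ag=v_++v_-$, where $v_\sigma$ has one heat particle and two particles of type $\sigma$. On its support $|T|\asymp q$. Where $K>Q$ we have $M=K$. By \eqref{eq:split}, the contribution of this region to \eqref{eq:heat} is
\[
\prec q^2Q^{-1/2}=q^{5/3}.
\]
For the rest put $U=T^{-1}\1_{K\le Q}v_\sigma$. Then $\|U\|^2\le CQ$, $U$ is supported in $\F(\sigma,Q)$, and $(w,U)=0$. Since $\lambda+Q^2\le2q$ and $qQ=q^{5/3}$, by \eqref{eq:R2} it suffices to show that
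\[
\|\omega^{1/2}AU\|^2\prec q\|U\|^2 .
\]
There are four kinds of terms.
\begin{itemize}
\item Splittings other than $\sigma\to(\sigma,\sigma)$ give the factor $Q^{3/2}=q$, by Lemma \ref{lem:nr}.
\item For $\sigma\to(\sigma,\sigma)$ we have $\omega\le K^{-2}(K\vee Q)^{1/2}$, so $k^2\int\omega\,dk_1\le C|k|Q^{1/2}\le Cq$.
\item If the two sound particles merge, the outgoing wave number is of order $q$. Then \eqref{eq:merge} gives the factor $Qq^{2-5/3}=q$.
\item If the heat particle merges, \eqref{eq:merge} applies with $L=2q$ and $k^2\omega\le1$.
\end{itemize}
This proves \eqref{eq:heat}.

\subsection{Two sound modes}

Let $J_{\sigma\sigma}\ne0$ for some $\sigma=\pm$. Take $\ell=\lambda^{-2/3}$ and $g=\int f^\circ(x)\,dx$, with particles of type $\sigma$. Truncate $g$ in $m$ and $|k|_\infty$ as in the proof of Lemma \ref{lem:step}.

The part of degree zero of \eqref{eq:cov} gives $\int f_2(k,\xi-k)\,dk=2\pi$ for small $\xi\ne0$, and hence for $\xi=0$. By \eqref{eq:high} the range $|k|>1$ contributes $o(1)$ to this integral. So $|(w,g)|\asymp1$.

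By \eqref{eq:Af}, $Ag=A'g$ up to a negligible error. Lemma \ref{lem:nr}, \eqref{eq:low} and \eqref{eq:high} give $|\Phi(Ag)|^2\prec\ell^{-1/2}$. The square of the right side of \eqref{eq:R2} obeys the same bound. Hence $\lambda^{-1/3}=\ell^{1/2}\prec\N^2$. This completes the proof of Theorem \ref{thm:all}. \qed

\appendix
\section{Thermodynamics}\label{app}

\emph{Normal modes.} The currents of $r,p,e$ are $-p_x$, $-V'(r_{x-1})$ and $-p_xV'(r_{x-1})$. Let $P(\mathsf r,\mathsf e)=-\tau$ be the pressure as a function of mean stretch and internal energy. Then $\varpi$ is the centered version of $P_{\mathsf r}r+P_{\mathsf e}e$. Integration by parts gives $\langle\pi r\rangle=\theta$ and $\langle\pi e\rangle=\theta\tau$. So $\zeta^0$ is orthogonal to $\varpi$, and
\begin{equation}\label{eq:c}
c^2=-P_{\mathsf r}+PP_{\mathsf e}\ge\theta/\operatorname{Var}(r).
\end{equation}
The linearized currents of $p$ and $\varpi$ are $\varpi$ and $c^2p$, which gives \eqref{eq:euler} for $a=\pm$. The current $j^0_x$ is a nonzero multiple of $p_x\pi_{x-1}$. Its Gibbs mean is a nonzero multiple of $\rho_+^2-\rho_-^2$, up to $O(|\rho|^3)$. Together with the symmetry $p\mapsto-p$, this gives \eqref{eq:G}.

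The number $G^+_{++}$ is the derivative of the eigenvalue $c$ along its eigenvector. This direction is isentropic and changes the stretch, and $-c^2$ is the derivative of $P$ with respect to $\mathsf r$ at constant entropy. So the two definitions of genuine nonlinearity agree. The direction of $\rho_0$ is tangent to the isobar, and $J^{\rm s}_{00}$ is the second derivative of $P$ in this direction. It is nonzero exactly when the isobar has nonzero curvature.

\emph{The hypotheses are generic.} Both $G^+_{++}$ and $J^{\rm s}_{00}$ are real analytic in $(\theta,\tau)$. It suffices to show that neither vanishes identically.

Suppose that $J^{\rm s}_{00}\equiv0$, so that all isobars are straight. Fix $\tau$ and let $\theta\to\infty$. The identity $\langle\pi r\rangle=\theta$ gives $\langle r^4\rangle\le C\theta$, while $\mathsf e\ge\theta/2-C$. So $\mathsf r$ must be constant on each isobar. Then the positive quantity $\partial_\tau\mathsf r=\operatorname{Var}(r)/\theta$ does not depend on $\theta$. But it tends to zero as $\theta\to\infty$, a contradiction.

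Suppose that $G^+_{++}\equiv0$, so that $c$ is constant on each isentrope. At fixed $\tau$ the entropy increases from $-\infty$ to $\infty$ with $\theta$. Each isentrope is therefore a connected curve on which $\tau$ takes all real values. For large $\tau$ let $V'(r_\tau)=\tau$. Then $(r-r_\tau)\pi\ge m_\tau(r-r_\tau)^2$ for all $r$, with $m_\tau\to\infty$. Taking expectations gives $\theta\ge m_\tau\operatorname{Var}(r)$. By \eqref{eq:c}, $c\to\infty$ along the isentrope, again a contradiction. This completes the proof of Theorem \ref{thm:visc}. \qed

\end{document}
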